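\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Bochner--Krall problem for orthogonal and multiple
orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all systems of $r\ge1$ weights whose type II multiple
orthogonal polynomials, taken along a path of multi-indices, are
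eigenfunctions of a differential operator of finite order. Each system
arises by a Darboux transformation from an explicit operator of order
$r+1$, and a local monodromy condition decides which transformations
occur. For $r=1$ this solves the Bochner--Krall problem in every order
and proves the conjecture of Magnus. For $r\ge2$ it shows that the
operators proposed by Horozov, Shapiro and Tater account for all
solutions. The proof counts the zeros that the singularities of the
weights force on the leading coefficient of the operator.

\vspace{2mm}\textbf{Keywords:} Bochner--Krall problem, multiple
orthogonal polynomials, differential equations, Darboux
transformations, Newton polygons.
\end{abstract}

\section{Introduction}

\subsection{Multiple orthogonal polynomials}

Multiple orthogonal polynomials share their orthogonality conditions
among several weights. They occur in Hermite--Pad\'e approximation,
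number theory and random matrix theory; see \cite[Chapter 23]{Ismail}.
To include complex weights and point masses, we work with linear
functionals $\mu_1,\dots,\mu_r$ on $\C[x]$. For a multi-index
$\vec n=(n_1,\dots,n_r)$, put
\[
 \U_{\vec n}=\operatorname{span}\{x^i\mu_j:\ 0\le i<n_j,\ 1\le j\le r\}.
\]
The index is \emph{normal} if $\U_{\vec n}$ annihilates no nonzero
polynomial of degree less than $|\vec n|=n_1+\dots+n_r$. There is then a
unique monic polynomial $P_{\vec n}$ of degree $|\vec n|$ annihilated by
$\U_{\vec n}$, the \emph{type II multiple orthogonal polynomial}.

A \emph{path} is a sequence $\vec n_0=\vec0,\vec n_1,\vec n_2,\dots$
whose steps are unit vectors, each of which is used infinitely often.
We write $P_k=P_{\vec n_k}$. The \emph{step-line} uses the $r$
directions in cyclic order. Every monic sequence satisfying
\begin{equation}\label{eq:rec}
 xP_k=P_{k+1}+\sum_{j=0}^r b_j(k)P_{k-j},\qquad
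 b_r(k)\ne0\quad(k\ge r),
\end{equation}
is the step-line sequence of $r$ functionals, namely the first $r$
members of its dual basis. For $r=1$ these are the orthogonal
polynomials of a quasi-definite functional.

\subsection{Differential equations for orthogonal polynomials}

Filipuk, Van Assche and Zhang \cite{FVZ} constructed ladder operators
for multiple orthogonal polynomials and deduced differential equations
of order $r+1$. The coefficients of these equations depend on the
multi-index. A classical question is when the index can be made to
enter through an eigenvalue alone:
\begin{equation}\label{eq:BK}
 LP_k=\lambda_kP_k\quad(k\ge0),
\end{equation}
where $L$ is a fixed linear differential operator of some order
$N\ge1$.

For $r=1$ this is the Bochner--Krall problem. Bochner \cite{Bochner}
settled $N=2$; the solutions are the Hermite, Laguerre, Jacobi and
Bessel polynomials. Krall \cite{Krall1,Krall2} showed that $N$ is even
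and settled $N=4$. Examples of arbitrarily high order are obtained by
adding masses, or derivatives of masses, at the endpoints of Laguerre
and Jacobi weights with integer parameters \cite{KK1,KK2,GHH,GY}.
Magnus conjectured that every positive solution is a classical weight
plus endpoint masses; see the survey \cite{EKLW}. The closest results
known to us treat special shapes of the leading coefficient of $L$:
a constant in \cite{KYY}, and the Jacobi shape in \cite{KL}. Bergkvist,
Rullg{\aa}rd and Shapiro \cite{BRS} proved that the Jacobi shape is
forced for measures of Nevai type.

For $r\ge2$, Horozov \cite{Horozov} constructed a large family of
solutions of \eqref{eq:rec}--\eqref{eq:BK}. Horozov, Shapiro and Tater
\cite{HST} conjectured that there are no others apart from Darboux
transformations, and proved this for operators of order three. We know
of no earlier classification for arbitrary $N$, even when $r=1$.

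We give such a classification for all $r$ and $N$. The use of repeated
commutators with $x$ comes from Duistermaat and Gr\"unbaum \cite{DG}.
Our local condition resembles the conditions on bispectral Darboux
transformations in \cite{BHY}, and we study operators between
commensurable modules in the spirit of \cite{CH}. The main new step is
a sharp lower bound for the vanishing of the leading coefficient at each
singular point. It is obtained from high powers of the operator, which
makes it insensitive to point masses.

\section{Statement of the results}

\subsection{Moment modules}

Write $\partial=d/dx$ and $D=x\partial$. The formal adjoint of
$L=\sum\ell_j\partial^j$ is $L^*=\sum(-\partial)^j\ell_j$. Let
$\F=\C((x^{-1}))$, with the usual degree. For $y\in\F$ and $P\in\C[x]$,
let $\langle y,P\rangle$ be the coefficient of $x^{-1}$ in $yP$. This
identifies functionals with $\F/\C[x]$, and $\mu_j$ is represented by
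its Stieltjes series
\[
 f_j=\sum_{k\ge0}\langle\mu_j,x^k\rangle x^{-k-1}.
\]
We have $\langle L^*y,P\rangle=\langle y,LP\rangle$ when $L$ has
polynomial coefficients. Rational functions correspond to finite
combinations of point masses and their derivatives.

If $1,f_1,\dots,f_r$ are linearly independent over $\C(x)$ and $r\ge1$,
we call
\[
 \M=\C[x]\oplus\C[x]f_1\oplus\dots\oplus\C[x]f_r
\]
a \emph{moment module}. Equivalently, $\M$ is a finitely generated
$\C[x]$-submodule of $\F$, of rank at least two, with
$\M\cap\C(x)=\C[x]$.

An element is \emph{$B$-finite} if its images under the powers of $B$
span a finite-dimensional space, and $B$ is \emph{locally finite} on a
space of such elements. A \emph{Bochner operator} for $\M$ is an
operator $L=\sum\ell_j\partial^j$ of positive order, with polynomial
coefficients and $\deg\ell_j\le j$, such that $L^*$ preserves $\M$ and
is locally finite on it.

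\begin{proposition}\label{prop:dict}
\textup{(a)} If all indices of a path are normal and \eqref{eq:BK}
holds, then the $f_j$ define a moment module for which $L$ is a Bochner
operator.

\textup{(b)} Let $L$ be a Bochner operator for a moment module $\M$.
Then $\M/\C[x]$ has a basis $\mu_1,\dots,\mu_r$ over $\C[x]$ and a path
on which all but finitely many indices are normal, and $P_k$ is an
eigenfunction of $L$ at every normal index of this path.
\end{proposition}

For $r=1$ the basis in (b) is unique up to a constant factor.

\subsection{The classification}

The following operators are called \emph{basic}:
\begin{itemize}
\item[(I)] $L_0=D+q(G)$ with $G=R(D)\partial$, where $R$ and $q$ are
polynomials of degrees $p-1\ge0$ and $l\ge1$, with $q(0)=0$ and
$pl\ge2$;
\item[(II)] $L_0=\sigma\partial^2+\tau\partial$ with $\deg\sigma=2$ and
$\deg\tau\le1$.
\end{itemize}
Type (II) contains the Jacobi and Bessel operators. Type (I) is the
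family of \cite{Horozov}. It has order $pl$, and for $pl=2$ it gives the
Hermite and Laguerre operators. If $zF'(z)=q(z)$ and $F(0)=0$, its
eigenpolynomials are $e^{F(G)}x^n$, and the $L_0^*$-finite series are
spanned by $e^{-F(G^*)}x^j$, $j\in\Z$. The adjoint of a basic operator
is again basic, up to a sign and an additive constant.

\begin{theorem}\label{thm:main}
Let $L$ be a Bochner operator of order $N$ for a moment module $\M$ of
rank $r+1$. After a translation of $x$ there are a moment module $\M^0$
and a basic Bochner operator $L_0$ for $\M^0$, of order $r+1$ and with
leading coefficient $\phi$, such that:
\begin{itemize}
\item[\textup{(a)}] $\phi^K\M\subset\M^0$ and $\phi^K\M^0\subset\M$ for
some $K\ge0$;
\item[\textup{(b)}] $r+1$ divides $N$, and the leading coefficient of
$L$ is a constant multiple of $\phi^{N/(r+1)}$;
\item[\textup{(c)}] $LW=W\chi(L_0)$ for a polynomial $\chi$ and a
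nonzero differential operator $W$ with polynomial coefficients.
\end{itemize}
\end{theorem}

By (a), the weights differ from those of $L_0$ by rational combinations
and by masses (and their derivatives) at the zeros of $\phi$. By (c),
the eigenpolynomials of $L$ of large degree are the images under $W$ of
those of $L_0$. For $r\ge2$ only type (I) occurs. This proves the
conjecture of \cite{HST} for all recurrences \eqref{eq:rec}, in the form
given by (c). Recurrences in which $b_r(k)$ vanishes for some $k\ge r$
are not treated here.

To say which modifications occur, let $\E=\C(x)\M$. For $a\in\C$ put
$t=x-a$, $\cO=\C[[t]]$ and
\[
 \E_a=\C((t))\otimes_{\C(x)}\E,\qquad \M_a=\cO\otimes_{\C[x]}\M .
\]
Under condition (i) below, $\E$ is closed under $\partial$ (see
Section~\ref{sec:local}). An \emph{endomorphism} of $\E_a$ is a
$\C((t))$-linear map that commutes with $\partial$. At a regular
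singular point the endomorphisms form the commutant of the monodromy.

\begin{theorem}\label{thm:crit}
A moment module $\M$ has a Bochner operator if and only if
\begin{itemize}
\item[\textup{(i)}] after a translation, $\E=\C(x)\M^0$ for a moment
module $\M^0$ with a basic Bochner operator, and
\item[\textup{(ii)}] for each $a\in\C$, every endomorphism of $\E_a$
maps $\M_a$ into itself.
\end{itemize}
\end{theorem}

\subsection{Orthogonal polynomials}

A quasi-definite functional $u^0$ is \emph{classical} if
\begin{equation}\label{eq:pearson}
 (\sigma u^0)'=\psi u^0,\qquad \sigma\ne0,\quad\deg\sigma\le2,
 \quad\deg\psi\le1 .
\end{equation}
Up to an affine change of variable, these are the Hermite, Laguerre,
Jacobi and Bessel functionals \cite{Maroni}. At a simple zero $a$ of
$\sigma$, the number $\alpha_a=\psi(a)/\sigma'(a)-1$ is the usual
Laguerre or Jacobi parameter.

\begin{theorem}\label{thm:BK}
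The orthogonal polynomials of a quasi-definite functional $u$ are
eigenfunctions of a differential operator of positive order if and only
if
\[
 u=u^0+\sum_a\sum_{i=0}^{m_a}c_{a,i}\,\delta_a^{(i)},
\]
where $u^0$ is classical and $a$ runs over the simple zeros of $\sigma$
for which $\alpha_a$ is a nonnegative integer.
\end{theorem}

The new part is the necessity; for the construction of these families
see \cite{KK1,KK2,GHH,GY}. Our proof covers both directions.

\begin{corollary}[Magnus' conjecture]\label{cor:magnus}
Let $\nu$ be a positive measure on $\mathbb R$ with infinite support and
finite moments. Its orthogonal polynomials are eigenfunctions of a
differential operator of positive order if and only if, up to a real
affine map and a positive factor, $\nu$ is one of
\begin{gather*}
 e^{-x^2}dx,\qquad x^\alpha e^{-x}1_{(0,\infty)}\,dx+M_1\delta_0,\\
 (1-x)^\alpha(1+x)^\beta1_{(-1,1)}\,dx+M_1\delta_1+M_2\delta_{-1}.
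\end{gather*}
Here $\alpha,\beta>-1$ and $M_1,M_2\ge0$, with $\alpha\in\Z$ if $M_1>0$
and $\beta\in\Z$ if $M_2>0$.
\end{corollary}

\subsection{Outline of the paper}

Section~\ref{sec:structure} determines the singular points of $\E$ and
constructs the basic operator. Section~\ref{sec:crit} constructs
intertwining operators and completes the proofs of
Theorems~\ref{thm:main} and~\ref{thm:crit} and
Proposition~\ref{prop:dict}. Section~\ref{sec:one} treats $r=1$, and
Section~\ref{sec:ex} gives examples.

\section{Proof of Theorem \ref{thm:main} (a) and (b)}
\label{sec:structure}

In this section $\M$ is a moment module of rank $r+1$ with a Bochner
operator $L$, and
\[
 A=L^*=\sum_{j=0}^Na_j\partial^j,\qquad \deg a_j\le j .
\]
Up to sign, $a_N$ is the leading coefficient of $L$.

\subsection{Formal structure at a point}\label{sec:local}

The $(N-1)$-fold commutator of $A$ with $x$ is a nonzero multiple of
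$Na_N\partial+a_{N-1}$, and it preserves $\M$. Hence $\E$ is closed
under $\partial$. In other words, the weights satisfy a Pearson system.

At $a=\infty$ we use $t=1/x$ and define $\E_\infty$ as before. At every
point let $\theta=t\,d/dt$. Let $\omega$ be a polynomial in $t^{-1/e}$
without constant term, where the \emph{ramification index} $e\ge1$ is
minimal. For $\gamma\in\C$ and $k\ge1$, put
\[
 V(\omega,\gamma,k)=\bigoplus_{i=0}^{k-1}\C((t^{1/e}))\,
 E_\omega t^\gamma\log^it,\qquad
 \theta E_\omega=\omega E_\omega,\quad E_0=1 .
\]
The Levelt--Turrittin theorem says that every finite-dimensional
differential module over $\C((t))$ is a direct sum of such modules
\cite{Levelt,Sabbah}. Replacing $\omega$ by one of its $e$ Galois
conjugates, or $\gamma$ by $\gamma+1/e$, gives an isomorphic module.

Fix such a decomposition of each $\E_a$. The $\omega$ of the summands,
together with their conjugates, are the \emph{factors} at $a$. The
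\emph{slope} of a factor is its degree in $t^{-1}$, and is $0$ for
$\omega=0$. For each $\omega$ we use one representative $\gamma$ from
each class modulo $\frac1e\Z$, and we represent the integers by $0$.
Since $1\in\E$ and $\partial1=0$, a summand with $\omega=\gamma=0$
occurs at every point.

We call $a$ \emph{regular} if $0$ is its only factor. In that case let
$k_\gamma$ be the largest $k$ that occurs with the exponent $\gamma$,
and put
\[
 \cR_a(y)=\prod_\gamma(y-\gamma)^{k_\gamma},\qquad p_a=\deg\cR_a .
\]
We call $a$ \emph{trivial} if it is regular with $p_a=1$, and
\emph{singular} otherwise.

Give $E_\omega t^{\gamma+j}\log^it$ the \emph{order} $j$, and let
$\Lambda_a\subset\E_a$ consist of the elements of order at least $0$ in
every summand. A \emph{lattice} in $\E$ (or in $\E_a$) is a finitely
generated spanning module over $\C[x]$ (or over $\cO$). A lattice in
$\E$ is determined by its completions at the finite points, and finitely
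many of these may be changed at will. An operator with rational
coefficients preserves it exactly when it preserves all of these
completions.

If $a_N(a)\ne0$, then $\M_a$ is stable under $\partial$, so it has a
basis of solutions of $\partial v=0$. Thus $a$ is trivial and
$\M_a=\Lambda_a$. The $\Lambda_a$, $a\in\C$, are therefore the
completions of a lattice $\Lambda\subset\E$. A nonzero solution of
$\partial v=0$ has order exactly $0$. Hence $\Lambda\cap\C(x)=\C[x]$,
and $\Lambda$ is a moment module. At a finite regular point,
\begin{equation}\label{eq:deligne}
 \theta\Lambda_a\subset\Lambda_a,\qquad
 \cR_a(\theta)\Lambda_a\subset t\Lambda_a .
\end{equation}

For a nonzero operator $B=\sum c_j(t)\theta^j$, write
\[
 B_\omega=\sum c_j(t)(\theta+\omega)^j
 =t^{-h_\omega}I_\omega(\theta)+\text{terms with higher powers of }t,
\]
with $I_\omega\ne0$. We call $h_\omega=h_\omega(B)$ the \emph{height}
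and $I_\omega$ the \emph{indicial polynomial}. Heights, and degrees of
indicial polynomials, are additive under products. For $B=A$ we have
\begin{equation}\label{eq:cN}
 \ord c_N=\ord_aa_N-N\quad(a\in\C),\qquad
 \ord c_N=N-\deg a_N\quad(a=\infty).
\end{equation}

\subsection{Four lemmas}

\begin{lemma}\label{lem:newton}
Let $B=\sum c_j\theta^j\ne0$ have Puiseux series as coefficients, and
let $s>0$. Put $w=\max_j(js-\ord c_j)$ and $\Pi(y)=\sum\hat c_jy^j$,
where $\hat c_j$ is the leading coefficient of $c_j$ and the sum is over
the $j$ that attain the maximum. Let $\omega=\rho t^{-s}+{}$terms of
higher order, and let $k\ge0$ be the multiplicity of $\rho\in\C$ as a
zero of $\Pi$. Then $B_\omega=\sum\tilde c_j\theta^j$ with
$\ord\tilde c_j\ge js-w$, and equality holds for $j=k$. In particular,
\[
 h_\omega\ge w-sk,\qquad \deg I_\omega\le k .
\]
\end{lemma}

\begin{proof}
Give $t$ the weight $-1$ and $\theta$ the weight $s$. Since $s>0$,
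commutators lower the weight. So the part of $B_\omega$ of top weight is
$t^{-w}\Pi(t^s\theta+\rho)$, computed as if the variables commuted. This
gives the claim on $\tilde c_j$. For $j>k$ we get
$-\ord\tilde c_j<w-sk\le h_\omega$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $a\in\C$, and suppose that $B$ preserves a lattice in $\E_a$. Let
$V(\omega,\gamma_i,k_i)$ be summands of $\E_a$ with distinct
$\gamma_i$. Then
\[
 \deg I_\omega\ge e\,h_\omega\sum_ik_i .
\]
\end{lemma}

\begin{proof}
We may assume that $h=h_\omega>0$. The lattice lies between
$t^C\Lambda_a$ and $t^{-C}\Lambda_a$ for some $C$. Hence
$B^nt^C\Lambda_a\subset t^{-C}\Lambda_a$ for all $n$. The operator $B^n$
has height $nh$, and its indicial polynomial $I^{(n)}$ has degree
$n\deg I_\omega$. Let $j\in\frac1e\Z$ with $C\le j<nh-C$. Then
$I^{(n)}(\theta)$ must annihilate $t^{\gamma_i+j}\log^mt$ for $m<k_i$,
so $\gamma_i+j$ is a zero of $I^{(n)}$ of multiplicity at least $k_i$.
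Therefore
\[
 n\deg I_\omega\ge e(nh-2C-1)\sum_ik_i .
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

Call an operator with rational coefficients \emph{bounded} if
$h_\omega\le0$ for every factor $\omega$ at $\infty$. Since $0$ is a
factor, the coefficient of $\partial^j$ in a bounded operator has degree
at most $j$.

\begin{lemma}\label{lem:infty}
An operator $B$ that preserves a lattice $\cN\subset\E$ is locally
finite on $\cN$ if and only if it is bounded.
\end{lemma}

\begin{proof}
A bounded $B$ preserves the spaces $\cN\cap t^{-n}\Lambda_\infty$, which
are finite-dimensional and exhaust $\cN$. Conversely, suppose that
$h_\omega>0$. Take $y\in\cN$ with a nonzero component in a summand
$V(\omega,\gamma,k)$. After multiplying $y$ by a high power of $x$, the
order $j$ of this component satisfies $I_\omega(\gamma+j')\ne0$ for all
$j'\le j$. The component of $B^ny$ then has order $j-nh_\omega$, so the
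$B^ny$ are linearly independent.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\cN\subset\F$ be a $\C[x]$-module of rank at least two. Let $B$ be
a bounded operator of positive order that preserves $\cN$ and is locally
finite on it. Then $Bx^j=\lambda(j)x^j+{}$lower terms, with a
nonconstant polynomial $\lambda$, and $\cN$ is the set of all $B$-finite
elements of $\F$.
\end{lemma}

\begin{proof}
Take $y_1,y_2\in\cN$ independent over $\C(x)$. By counting coefficients,
some nonzero $g_1y_1+g_2y_2$ with polynomials $g_i$ of degree at most
$n$ has degree at most $C-n$. So $\cN$ has elements of arbitrarily
negative degree, and hence of every degree.

If $\lambda$ were constant, then $B-\lambda$ would have height $h_0<0$.
For $y\in\cN$ of very negative degree, $(B-\lambda)^ny$ would have
degree $\deg y+nh_0$ for every $n$. This contradicts local finiteness.

Now let $y\in\F$ be a generalized eigenvector with eigenvalue $v$.
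Choose $K$ such that $\lambda(j)\ne v$ for $j<-K$, and choose
$\tilde y\in\cN$ with $\deg(y-\tilde y)<-K$. On the finite-dimensional
invariant space generated by $y$ and $\tilde y$, the spectral projection
$\pi$ belonging to $v$ is a polynomial in $B$. So
$y-\pi\tilde y=\pi(y-\tilde y)$ has degree less than $-K$ and lies in
the generalized eigenspace of $v$. It must be zero, and
$y=\pi\tilde y\in\cN$.
\end{proof}

If $\E'\subset\E$ is a $\C(x)$-subspace closed under $\partial$, then
$A$ preserves $\E'\cap\M$. Lemma~\ref{lem:unique} therefore gives
\begin{equation}\label{eq:irred}
 \dim_{\C(x)}\E'\ge2\quad\Longrightarrow\quad\E'=\E .
\end{equation}

\subsection{The zeros of the leading coefficient}

\paragraph{A finite regular point.}
By \eqref{eq:cN}, $h_0(A)\ge N-\ord_aa_N$. Lemma~\ref{lem:finite} gives
$N\ge\deg I_0\ge p_ah_0$. Hence
\begin{equation}\label{eq:reg}
 \ord_aa_N\ge N\Bigl(1-\frac1{p_a}\Bigr).
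\end{equation}

\paragraph{A finite irregular point.}
Let $s=l/d$, in lowest terms, be the largest slope at $a$, and apply
Lemma~\ref{lem:newton} to $A$. Since $\ord_aa_N\le N$, we have
$w\ge Ns$. A factor of slope $s$ has $e\ge d$, and its conjugates have
$d$ distinct leading coefficients. By Lemmas~\ref{lem:newton}
and~\ref{lem:finite}, each of these is a zero of $\Pi$ whose
multiplicity $k$ satisfies $k\ge d(w-sk)$. The factor $0$ shows likewise
that the multiplicity $k_0$ of the zero $0$ satisfies $k_0\ge w-sk_0$.
Therefore
\[
 N\ge w\Bigl(\frac{d^2}{l+1}+\frac d{d+l}\Bigr)
 \ge N\Bigl(\frac{ld}{l+1}+\frac l{d+l}\Bigr).
\]
The last bracket equals $1$ for $l=d=1$ and exceeds $1$ otherwise. So
$l=d=1$, and equality holds throughout. This means that $w=N$, that
$a_N$ is a multiple of $(x-a)^N$, and that $\Pi$ is a multiple of
$y^{N/2}(y-\rho)^{N/2}$ for some $\rho\ne0$.

Consider any factor at $a$. Its coefficient of $t^{-1}$ is a zero of
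$\Pi$, since otherwise $\deg I_\omega=0$ and $h_\omega>0$, contrary to
Lemma~\ref{lem:finite}. So $h_\omega\ge N/2\ge\deg I_\omega$, and
Lemma~\ref{lem:finite} gives $e\sum k_i=1$. We conclude that
\begin{equation}\label{eq:bessel}
 \E_a\text{ is a sum of copies of $V(0,0,1)$ and of a single }
 V(\rho/t,\gamma,1).
\end{equation}

\paragraph{The point at infinity.}
Suppose that $\infty$ is irregular, with largest slope $s=l/d$ in lowest
terms. Since $A$ is bounded, Lemma~\ref{lem:newton} gives $k\ge w/s$ for
the multiplicities in $\Pi$ of $0$ and of the $d$ leading coefficients
of the conjugates of a factor of slope $s$. So $(d+1)w\le Ns$. By
\eqref{eq:cN}, $w\ge Ns-N+\deg a_N$. Hence
\begin{equation}\label{eq:inf}
 \deg a_N\le N\Bigl(1-\frac l{d+1}\Bigr).
\end{equation}

Suppose that equality holds in \eqref{eq:inf}. Then $\Pi$ has only these
$d+1$ zeros, each of multiplicity
\[
 k=\frac ws=\frac N{d+1}.
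\]
The coefficient of $t^{-s}$ in any factor is one of these zeros, since
otherwise its height would be at least $w>0$.

We claim that this coefficient determines the factor. Suppose that
$\omega\ne\omega'$ share it, so that $\omega'-\omega$ has a slope $s'$
with $0<s'<s$. The coefficients of $A_\omega$ satisfy
\[
 \ord\tilde c_j\ge\max\{0,(j-k)s\},\qquad\ord\tilde c_k=0 .
\]
So $js'-\ord\tilde c_j$ is largest only for $j=k$.
Lemma~\ref{lem:newton}, applied to $A_\omega$, $s'$ and
$\omega'-\omega$, gives $h_{\omega'}(A)\ge ks'>0$. This is a
contradiction.

Thus, in the case of equality, the factors at $\infty$ are $0$ and the
conjugates of a single $\omega$, whose ramification index is $d$.

\subsection{Construction of the basic operator}\label{sec:basic}

\paragraph{Case I: all finite points are regular and at most one is
singular.}
Translate the singular point, if there is one, to $0$. Put
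$\cR=\cR_0$, $p=p_0$ and
\[
 G=x^{-1}\cR(D).
\]
Since $\cR(0)=0$, this operator has the form $R(D)\partial$ with
$\deg R=p-1$. By \eqref{eq:deligne}, both $D$ and $G$ preserve
$\Lambda$. For a factor of slope $s'$ at $\infty$, the height of $G$ is
$ps'-1$.

Let $s\ge0$ be the largest slope at $\infty$. If $ps\le1$, then $G$ is
bounded, and so it is locally finite on $\Lambda$. As $G$ lowers degrees
in $\F$, each element of $\Lambda$ is then annihilated by some
$G^n=x^{-n}\prod_{i<n}\cR(D-i)$. Such an element is a Laurent
polynomial, which contradicts $r\ge1$.

Hence $s=l/d>1/p$, that is, $pl\ge d+1$. By \eqref{eq:reg} and
\eqref{eq:inf},
\[
 N\Bigl(1-\frac1p\Bigr)\le\ord_0a_N\le\deg a_N
 \le N\Bigl(1-\frac l{d+1}\Bigr)\le N\Bigl(1-\frac1p\Bigr).
\]
All of these are equalities. So $pl=d+1$ divides $N$, and $a_N$ is a
multiple of $x^{N-N/p}$. The nonzero factors at $\infty$ are the
conjugates of one $\omega\in\C[x^{1/d}]$, of degree $l/d$ in $x$.

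At $\infty$ we have $D=-\theta$. The series $g=x^{-1}\cR(-\omega)$ lies
in $\C((x^{-1/d}))$ and has degree $ps-1=1/d$. So there is a polynomial
$q$ of degree $l$, with $q(0)=0$, such that $q(g)-\omega$ has degree at
most $0$. Put
\[
 A_0=D+q(G).
\]
The operator $G_\omega-g$ has height at most $(p-1)s-1=1/d-s$. Hence
$q(G_\omega)-q(g)$ has height at most $l/d-s=0$, and $h_\omega(A_0)\le0$.
Also $h_0(A_0)=0$. Thus $A_0$ is a bounded basic operator of order $pl$
that preserves $\Lambda$.

\paragraph{Case II: all other configurations.}
Since $\deg a_N\le N$, the estimates at finite points leave two
possibilities. Either there are exactly two finite singular points, both
regular with $p_a=2$, or there is exactly one, of the form
\eqref{eq:bessel}. Accordingly, $N$ is even and $a_N$ is a multiple of
$\sigma^{N/2}$, where $\sigma$ is the monic quadratic with simple zeros
at the two points, or with a double zero at the one point. By
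\eqref{eq:inf}, $\infty$ is regular. So every operator
\[
 A_0=\sigma\partial^2+\tau\partial,\qquad\deg\tau\le1,
\]
is bounded. We choose $\tau$ so that $A_0$ preserves $\Lambda$.

For two points, write $\cR_a(y)=y(y-\gamma_a)$ and prescribe
$\tau(a)=(1-\gamma_a)\sigma'(a)$ at both. Then
$A_0\in\sigma'(a)t^{-1}\cR_a(\theta)+\cO[\theta]$, and
\eqref{eq:deligne} applies. For one point take $\sigma=t^2$ and
$\tau=(2-\gamma)t-\rho$. Then $A_0$ preserves $\cO$, and it preserves
$\cO E_\omega t^\gamma$ for $\omega=\rho/t$ because
\[
 (A_0)_\omega=\omega(\theta-\gamma)+\theta(\theta+1-\gamma).
\]

\paragraph{The rank.}
In both cases $A_0$ is locally finite on the elements of $\Lambda$ of
negative degree. So it has an eigenvector $y$ there, and
$y\notin\C(x)$. The derivatives of $y$ span a space $\E'$ whose
dimension is at most the order of $A_0$. By \eqref{eq:irred}, either
$\E'=\E$, or $\dim\E'=1$ and $\E=\C(x)+\E'$ has dimension two. In either
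event, $r+1$ is at most the order of $A_0$.

In Case II this gives $r=1$. In Case I it gives $r+1\le d+1$, while the
factors at $\infty$ require $r+1\ge d+1$. Hence, in Case I,
\begin{equation}\label{eq:Einf}
 r=d,\qquad r+1=pl,\qquad
 \E_\infty=V(0,0,1)\oplus V(\omega,\gamma_\infty,1).
\end{equation}

Take $\M^0=\Lambda$, and let $L_0$ be $A_0^*$ with its sign and constant
term adjusted. The leading coefficient $\phi$ is a multiple of
$x^{(p-1)l}$ in Case I and of $\sigma$ in Case II. This proves part (b)
of Theorem~\ref{thm:main}. Part (a) follows because $\M_a=\Lambda_a$
whenever $a_N(a)\ne0$. Note that $\phi$ depends only on $\E$, up to a
constant factor, and that its zeros are the finite singular points.

\subsection{Two complements}\label{sec:compl}

First, in Case I,
\begin{equation}\label{eq:E0}
 \E_0=\bigoplus_\gamma V(0,\gamma,k_\gamma)^{\oplus l}.
\end{equation}
This is clear for $r=1$, where $(p,l)$ is $(1,2)$ or $(2,1)$. For
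$r\ge2$ the eigenvector $y$ generates $\E$. Let $n_\gamma$ be the number
of summands with exponent $\gamma$. Taking the coefficient of the
highest power of $\log t$ gives $n_\gamma$ independent homomorphisms
$\E_0\to t^\gamma\C((t))$. They send $y$ to independent eigenfunctions
of $A_0$ with the same eigenvalue. The leading exponent of such an
eigenfunction is a zero of $\prod_{i<l}\cR(\theta-i)$, and this
polynomial has $l$ distinct zeros in $\gamma+\Z$. So $n_\gamma\le l$,
and
\[
 pl=r+1\le\sum_\gamma n_\gamma k_\gamma\le pl
\]
proves \eqref{eq:E0}.

Second, let $r=1$ and let $a$ be a finite singular point. Then $\E_a$ is
either \emph{split}, that is, the sum of $V(0,0,1)$ and a nonisomorphic
$V(\omega,\gamma,1)$, or \emph{logarithmic}, that is, $V(0,0,2)$. Its
endomorphisms are spanned by the two projections in the first case, and
by the identity and $\sN=\partial/\partial(\log t)$ in the second. The
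lattices that are stable under them and meet $\C((t))\cdot1$ in $\cO$
are therefore
\begin{equation}\label{eq:lattices}
 \begin{aligned}
 &\cO\oplus\cO E_\omega t^\alpha,&&\alpha\in\gamma+\Z,&&\text{(split)},\\
 &\cO\oplus\cO(t^\alpha\log t+\eta),&&\alpha\in\Z_{\ge0},\
   \eta\in\C((t)),&&\text{(logarithmic)}.
 \end{aligned}
\end{equation}
Call a lattice in $\E$ \emph{standard} if it has this form with
$\eta=0$ at each finite singular point, and equals $\Lambda_a$ at the
trivial points. At a regular singular point it satisfies
\eqref{eq:deligne} with $\theta(\theta-\alpha)$ in place of
$\cR_a(\theta)$. So the formulas of Section~\ref{sec:basic}, with
$\alpha$ in place of $\gamma$, show that every standard lattice is
preserved by a bounded basic operator $A_0$ of order two.

\section{Proofs of Theorems \ref{thm:crit} and \ref{thm:main} (c)}
\label{sec:crit}

\subsection{Necessity}

Let $\M$ have a Bochner operator $L$, and let $A=L^*$. Condition (i)
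follows from Theorem~\ref{thm:main}(a). Let $\varphi$ be an endomorphism
of $\E_a$. It commutes with $A$, so $A$ preserves
$\M_a+\varphi\M_a$. Changing $\M$ at $a$ to this lattice gives an
$A$-stable lattice $\M^+\supset\M$. By Lemma~\ref{lem:infty}, $A$ is
locally finite on $\M^+$. By Lemma~\ref{lem:unique}, $\M^+=\M$. This is
condition (ii).

\subsection{Intertwining operators}

If (i) holds, the description of $\E$ in Section~\ref{sec:structure} is
available.

\begin{lemma}\label{lem:inter}
Let $\M$ satisfy \textup{(i)} and \textup{(ii)}. There are a lattice
$\M^0$, equal to $\Lambda$ in Case I and standard in Case II, and
nonzero differential operators $Q,Q'$ with rational coefficients, such
that
\[
 Q\M^0\subset\M,\qquad Q'\M\subset\M^0,\qquad
 h_\omega(Q)+h_\omega(Q')\le0
\]
for every factor $\omega$ at $\infty$.
\end{lemma}

\begin{proof}
At a trivial point the endomorphisms form a full matrix algebra, so (ii)
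gives $\M_a=t^n\Lambda_a$. Here $n=0$, because $\M\cap\C(x)=\C[x]$. Let
$S$ be the set of finite singular points. If $S$ is empty, take
$Q=Q'=1$.

Otherwise put $\pi=\prod_{a\in S}(x-a)$. Multiplying $\M$ by a power of
$\pi$ does not affect the assertion, so we may assume that
$\pi^K\M^0\subset\M\subset\M^0$. Put
\[
 X=\M^0/\M,\quad X'=\M/\pi^K\M^0,\quad c=\dim X,\quad c'=\dim X' .
\]
Then $c+c'=K(r+1)|S|$. In Case II, changing one exponent $\alpha$ of
$\M^0$ by $1$ changes the parity of $c$. So we may assume there that $c$
and $c'$ are even. We also set $l=1$ in Case II.

For $a\in S$, the summands of $\E_a$ are unramified and each occurs $l$
times, by \eqref{eq:E0} and Section~\ref{sec:compl}. Hence the algebra
\[
 \fe_a=\prod M_l\bigl(\C[\sN]/(\sN^{k})\bigr),
\]
with one factor for each distinct summand $V(\omega,\gamma,k)$, acts on
$\E_a$ by endomorphisms. It preserves $\M_a$ and $\M^0_a$. We need two
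facts about it.
\begin{itemize}
\item The module $t^j\Lambda_a/t^{j+nl}\Lambda_a$ is free of rank $n$.
Indeed, $\fe_a$ preserves the span of the monomials of each order, and
this span is a column of $\fe_a$.
\item For every finite-dimensional module $Y$ we have
$\dim\operatorname{Hom}_{\fe_a}(Y,\fe_a)=\dim Y$. Indeed, the coefficient
of $\sN^{k-1}$ in the trace defines a nondegenerate associative form,
which identifies $\fe_a$ with its dual.
\end{itemize}

Let $A_0$ be the basic operator that preserves $\M^0$. In Case I put
$B_i=G^i$. In Case II put $B_{2i}=x^i$ and $B_{2i+1}=x^i[A_0,x]$. These
operators preserve $\M^0$. The operators $B_iA_0^j$ are linearly
independent, because for the factor $0$ at $\infty$ no two of them have
both the same height and the same degree of indicial polynomial. The
same holds for the $A_0^jB_i$. At each $a\in S$, the heights of $A_0$
are at most $l$.

Consider the space of operators
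\[
 Q_1=\sum_{i=0}^{c}\sum_{j=0}^{n-1}q_{ij}B_iA_0^j,\qquad q_{ij}\in\C,
\]
of dimension $(c+1)n$. For each $a\in S$, such an operator induces an
$\fe_a$-linear map $\M^0_a\to X_a$ that vanishes on
$t^{nl+C}\Lambda_a$, with $C$ independent of $n$. By the first fact,
these maps form a space of dimension at most $n\dim X_a+O(1)$. Summing
over $S$ gives $cn+O(1)$. So for large $n$ some nonzero $Q_1$ maps
$\M^0$ into $\M$.

Similarly, an operator
\[
 Q'=\sum_{i=0}^{c'}\sum_{j=0}^{n-1}q'_{ij}A_0^jB_i\pi^{-K}
\]
induces $\fe_a$-linear maps $X'_a\to t^{-nl-C}\Lambda_a/\M^0_a$. Up to a
submodule of bounded dimension, the target is free of rank $n+O(1)$. By
the second fact, these maps form a space of total dimension at most
$c'n+O(1)$. So some nonzero $Q'$ maps $\M$ into $\M^0$.

In Case II take $Q=Q_1$. Then
$h_0(Q)+h_0(Q')\le c/2+c'/2-K|S|=0$.

In Case I we record heights at $\infty$ as pairs $(h_0,h_\omega)$. The
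heights of $G$ are $(-1,1/r)$ and those of $x$ are $(1,1)$. So the
heights of $Q_1$ and $Q'$ add up to at most
\[
 \bigl(-K,\ (c+c')/r-K\bigr)=(-K,K/r).
\]
Since $GA_0=(A_0+1)G$, we can write
\[
 xG=\cR\bigl(A_0-q(G)\bigr)=\cR(A_0)+YG,
\]
where $Y$ is a polynomial in $A_0$ and $G$. The operator $T=x-Y$
preserves $\Lambda$, and $TG=\cR(A_0)$ is nonzero and bounded. So $T$
has heights at most $(1,-1/r)$, and $Q=Q_1T^K$ has the required
properties.
\end{proof}

\paragraph{Sufficiency in Theorem \ref{thm:crit}.}
The operator $A=QA_0Q'$ has positive order, is bounded, and preserves
$\M$. It also preserves $\M\cap\C(x)=\C[x]$, so its coefficients are
polynomials. By Lemma~\ref{lem:infty}, $A^*$ is a Bochner operator for
$\M$.

\paragraph{Proof of Theorem \ref{thm:main} (c).}
We use the module $\M^0$ of Lemma~\ref{lem:inter}; parts (a) and (b)
hold for it as well. Every bounded operator that preserves $\M^0$ is a
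polynomial in $A_0$. Indeed, if its order is positive, then by part (b)
the order can be lowered by subtracting a multiple of a power of $A_0$;
and if its order is zero, it is a constant.

Hence, with $A=L^*$,
\[
 Q'Q=\chi_0(A_0),\qquad Q'AQ=\chi_1(A_0)
\]
for polynomials $\chi_0,\chi_1$. Let $\lambda^0(j)$ be the coefficient
of $x^j$ in $A_0x^j$; it is a nonconstant polynomial. Comparing indicial
polynomials at $\infty$ shows that $\chi_0(\lambda^0(j))$ divides
$\chi_1(\lambda^0(j))$. So $\chi_1=\chi\chi_0$ for a polynomial $\chi$.
Then $Q'AQ=\chi(A_0)Q'Q$, and cancelling $Q$ gives $Q'A=\chi(A_0)Q'$.
The coefficients of $Q'$ are polynomials, because $Q'$ preserves
$\C[x]$. Take adjoints and put $W=(Q')^*$. Since $A_0^*$ is an affine
function of $L_0$, this proves (c).

\subsection{Proof of Proposition \ref{prop:dict}}

(a) By normality $\dim\U_{\vec n_k}=k$ for every $k$. So the $\mu_j$ are
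independent over $\C[x]$, and $\M$ is a moment module. Since $L$ does
not raise the degree of any polynomial, its coefficients are polynomials
with $\deg\ell_j\le j$. The space $\U_{\vec n_k}$ is the annihilator of
$\{P_i:i\ge k\}$, so it is invariant under $L^*$. Now $L^*$ preserves
the series of negative degree and the polynomials of each bounded
degree. Therefore it preserves $\M$ and is locally finite on it.

(b) The module $\U=\M/\C[x]$ embeds in $\E_\infty/\C((t))\cdot1$. By
Section~\ref{sec:basic}, this quotient is a module
$V(\omega,\gamma,1)$ with ramification index $r$. Define the
\emph{growth} of an element of $\U$ as minus its order there.

Growth takes values in $\frac1r\Z$, increases by $1$ under
multiplication by $x$, and is not increased by $A=L^*$. The elements of
growth at most $n$ form a space of dimension $rn+O(1)$, and this
dimension jumps by at most one at each value. So every class modulo $\Z$
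is attained. Choose $\mu_j$ of least growth in the $j$-th class. Then
the $x^i\mu_j$ form a basis of $\U$, and listing them by increasing
growth defines a path with $A\,\U_{\vec n_k}\subset\U_{\vec n_k}$. At a
normal index, the polynomials of degree at most $k$ annihilated by
$\U_{\vec n_k}$ form the line $\C P_k$. So $L$ preserves this line.

It remains to prove normality for large $k$. By Lemma~\ref{lem:unique},
$\U$ is the direct sum of the duals of the generalized eigenspaces of
$L$ in $\C[x]$. So the eigenvalues of $A$ along the path are a
rearrangement of the eigenvalues of $L$ along the degree filtration. For
large $k$ both sequences are nonconstant polynomials in $k$, the former
being given by $I_\omega$. Their moduli are thus eventually strictly
increasing, and for large $k$ their first $k$ terms agree as multisets
and do not recur. Then $\U_{\vec n_k}$ is dual to the space of
polynomials of degree less than $k$, which is normality.

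\section{Proof of Theorem \ref{thm:BK}}\label{sec:one}

Let $f$ be the Stieltjes series of $u$ and $\M=\C[x]\oplus\C[x]f$. By
Proposition~\ref{prop:dict}, the orthogonal polynomials of $u$ satisfy
\eqref{eq:BK} if and only if $\M$ has a Bochner operator.

Suppose that it has one. By Theorem~\ref{thm:crit}, each $\M_a$ at a
singular point has the form \eqref{eq:lattices}. Let $\M^0$ be the
standard lattice obtained by deleting the terms $\eta$. The lattices
$\M$ and $\M^0$ have the same image in $\E/\C(x)$, and they agree except
at the logarithmic points. Hence $\M^0=\C[x]\oplus\C[x]f^0$, where
$f-f^0$ is rational with finite poles only at these points.

Let $u^0$ be the functional of $f^0$, and let
$A_0=\sigma\partial^2+\tau\partial$ be the bounded operator that
preserves $\M^0$. It does not increase growth, so
\[
 [A_0,x]u^0=2\sigma(u^0)'+\tau u^0
\]
lies in the span of $u^0$ and $xu^0$. This is \eqref{eq:pearson}. At a
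simple zero $a$ of $\sigma$, the parameter $\alpha_a$ is the exponent
$\alpha$ in \eqref{eq:lattices}. So it is a nonnegative integer at a
logarithmic point and is not an integer at a split point.

If there is no logarithmic point, then $u=u^0$ is classical. Otherwise
$u^0$ is a nonzero solution of the Laguerre or the Jacobi equation
\eqref{eq:pearson}. In the Laguerre case $\psi$ is not constant, because
$f^0$ is not rational. No parameter is a negative integer. In the Jacobi
case the sum of the two parameters is either not an integer or is
nonnegative. These are the conditions under which the solution is
quasi-definite and unique up to a factor. So $u^0$ is classical, and $u$
has the stated form.

Conversely, let $u^0$ be classical. Its module has a Bochner operator of
order two with leading coefficient $\sigma$. By
Theorem~\ref{thm:main}(b), its finite singular points are the zeros of
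$\sigma$, and by Theorem~\ref{thm:crit} its local lattices there have
the form \eqref{eq:lattices}. A simple zero with
$\alpha_a\in\Z_{\ge0}$ is logarithmic. Adding derivatives of $\delta_a$
at such a point changes only $\eta$, so conditions (i) and (ii) persist.
Theorem~\ref{thm:crit} now gives a Bochner operator. \qed

\paragraph{Proof of Corollary \ref{cor:magnus}.}
The listed measures are covered by Theorem~\ref{thm:BK}. Conversely,
suppose that the functional $u$ of $\nu$ has the form in that theorem.
The complex conjugate of a Bochner operator is another one for the same
module. So the singular set is symmetric, and $\sigma$ can be taken
real. For large $K$, the functional $\sigma^{2K}u=\sigma^{2K}u^0$ is
positive definite and classical. It is therefore given by a Hermite,
Laguerre or Jacobi weight on a real interval. These moment problems are
determinate. Hence $\nu$ is such a weight plus masses at the zeros of
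$\sigma$. If $\alpha_a\notin\Z$, then $a$ is split, and a nonzero mass
at $a$ gives a lattice that is not of the form \eqref{eq:lattices}. \qed

\section{Some examples}\label{sec:ex}

\subsection{Weights of Pearson type}

Suppose that $r\ge2$ and that one weight satisfies a first-order
equation $(\sigma\mu_1)'=\psi\mu_1$, with polynomials $\sigma\ne0$ and
$\psi$ of any degree. Then $\C(x)+\C(x)f_1$ is a two-dimensional proper
subspace of $\E$ closed under $\partial$. By \eqref{eq:irred}, there is
no Bochner operator.

This applies to the multiple Hermite polynomials, to both kinds of
multiple Laguerre polynomials, and to the cubic exponential weights,
which are the examples in \cite{FVZ}. For these families, no choice of
path and no increase of the order turns the differential equations into
an eigenvalue problem.

\subsection{Macdonald weights with a point mass}

Let $r=2$, and consider on $(0,\infty)$ the weights
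\[
 \mu_1=2K_0(2\sqrt x),\qquad \mu_2=2\sqrt x\,K_1(2\sqrt x),
\]
with moments $n!^2$ and $n!\,(n+1)!$. Their step-line polynomials are
multiples of ${}_1F_2(-n;1,1;x)$, and they are eigenfunctions of the
basic operator $D-(D+1)^2\partial$; see \cite{VAY,BD}.

We have $D1=0$, $Df_1=-f_2$ and $Df_2=1-xf_1$. So $\E_0=V(0,0,3)$, the
local lattice is $\Lambda_0$, and $\sN$ acts on $\Lambda_0/x\Lambda_0$
by $f_1\mapsto-f_2\mapsto-1\mapsto0$.

Let $M\ne0$. The pair $(\mu_1+M\delta_0,\mu_2)$ has the local lattice
\[
 \cO+\cO(f_1+M/x)+\cO f_2 .
\]
It contains $x\Lambda_0$, $1$ and $f_2$, and so it is stable under
$\sN$. By Theorem~\ref{thm:crit}, this pair has a Bochner operator. The
growth of $\mu_2$ exceeds that of $\mu_1$ by $1/2$, so the path in
Proposition~\ref{prop:dict} is the step-line.

For the pair $(\mu_1,\mu_2+M\delta_0)$, the local lattice contains
$x\Lambda_0$ and $f_1$ but not $f_2$. It is not stable under $\sN$, and
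this pair has no Bochner operator of any order.

\end{document}
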